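\documentclass{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemme}[theo]{Lemma}
\newtheorem{corol}[theo]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\crit}{2^\star}
\newcommand{\pui}{\frac{n-2}{2}}
\newcommand{\ua}{u_\alpha}
\newcommand{\V}{\mathbf{V}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dv}{\operatorname{div}}
\numberwithin{equation}{section}

\title[Nodal blow-up without energy bounds]{Nodal blow-up without energy bounds for critical stationary Schr\"odinger-type equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe the sequences of solutions of $\Delta_g u+hu=|u|^{\crit-2}u$ in a closed manifold that are bounded from below, with no assumption on their energy. We treat every potential $h$ in dimensions $3\le n\le 6$, and the sign-changing Yamabe equation when $n\le 9$ or when the metric is locally conformally flat. Up to a uniformly bounded error, such solutions are sums of bubbles, whose number may tend to infinity. We obtain necessary conditions for blow-up in this generality: when the weak limit is bounded, the bubbles are distributed along a one-dimensional varifold, which is stationary for a conformal metric built from that limit. The bubbles may also act back on the limit, which then fails to solve the equation. We show that this happens in every dimension, and even for positive solutions when $n=6$.
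\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of the main results}

Let $(M^n,g)$, $n\ge3$, be a closed connected Riemannian manifold with scalar curvature $S_g$, and let $h_\alpha\to h$ in $C^1(M)$. We consider sequences of solutions $\ua\in C^2(M)$ of
\begin{equation}\label{eq}
\Delta_g\ua+h_\alpha\ua=|\ua|^{\crit-2}\ua\quad\text{in }M,
\end{equation}
where $\Delta_g=-\dv_g\nabla$ and $\crit=\frac{2n}{n-2}$. For $h_\alpha=c_nS_g$, with $c_n=\frac{n-2}{4(n-1)}$, this is the sign-changing Yamabe equation.

If $(\ua)$ is bounded in $H^1(M)$, only finitely many bubbles can form (Struwe \cite{Struwe}), and one may ask which conditions they must satisfy. Premoselli and Robert \cite{PR} found such conditions for one sign-changing bubble. Pointwise estimates for finitely many bubbles are due to Premoselli \cite{Prem}, and stability results to Premoselli--V\'etois \cite{PV2}. However, many of the known sequences of sign-changing solutions have unbounded energy. Those of del Pino--Musso--Pacard--Pistoia \cite{DMPP1,DMPP2}, for instance, contain more and more bubbles, arranged along circles or tori. These examples are built by imposing symmetries, and they leave open what a general sequence of this kind looks like.

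We answer this question for sequences that are bounded on one side. We assume throughout that
\begin{equation}\label{below}
\ua\ge -C_0\quad\text{in }M
\end{equation}
for some $C_0\ge 0$, and that one of the following holds:
\begin{itemize}
\item[(H1)] $3\le n\le 6$;
\item[(H2)] $7\le n\le 9$ and $h_\alpha=c_nS_g$ for all $\alpha$;
\item[(H3)] $n\ge7$, $g$ is locally conformally flat and $h_\alpha=c_nS_g$ for all $\alpha$.
\end{itemize}
We assume neither a bound on the energy nor the coercivity of $\Delta_g+h$. We let $p=\crit-1$ and
\[
B_0(y)=\Big(1+\frac{|y|^2}{n(n-2)}\Big)^{-\pui},\qquad
\kappa=\int_{\R^n}B_0^p\,dy,\qquad \mathcal E=\int_{\R^n}B_0^{\crit}dy .
\]
We denote by $U_{\xi,\mu}$ the bubble of center $\xi\in M$ and radius $\mu$ modeled on $B_0$; it is defined in \eqref{defU} below. Our first result is a pointwise estimate which is uniform in the number of bubbles.

\begin{theo}\label{th1}
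Assume \eqref{eq}, \eqref{below} and one of {\rm(H1)--(H3)}. There exists $C>0$ such that, for every $\alpha$, there are $N_\alpha\ge0$ points $x_{i,\alpha}\in M$ and radii $\mu_{i,\alpha}>0$ with
\[
\Big\|\ua-\sum_{i=1}^{N_\alpha}U_{x_{i,\alpha},\mu_{i,\alpha}}\Big\|_{L^\infty(M)}\le C,\qquad
\sum_{i=1}^{N_\alpha}\mu_{i,\alpha}^{\pui}\le C,
\]
and $\sqrt{\mu_{i,\alpha}}+\sqrt{\mu_{j,\alpha}}\le C\,d_g(x_{i,\alpha},x_{j,\alpha})$ for $i\ne j$. A subsequence of $(\ua)$ converges to some function $u$ in $W^{1,q}(M)$ for all $q<\frac n{n-1}$.
\end{theo}

The limit $u$ is bounded unless infinitely many bubbles keep a positive radius, and so are part of $u$ itself. Our main result identifies the equations satisfied by a bounded limit. It involves the function
\[
\Theta=\frac12\Big(h-\frac15S_g\Big)\ \text{ if }n=6,\qquad \Theta=0\ \text{ if }n\ne6 .
\]
By a \emph{varifold} we mean a finite nonnegative measure $\V$ on the unit sphere bundle $SM$. Its weight $\|\V\|$ is its projection on $M$, and its first variation along a vector field $X$ is $\delta\V(X)=\int_{SM}\langle\nabla_eX,e\rangle\,d\V(x,e)$. We also let
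\[
\mathcal S_u(X)=\int_M\Big[\langle\nabla_{\nabla u}X,\nabla u\rangle-\tfrac12(\dv X)|\nabla u|^2+\big(hu-|u|^{\crit-2}u\big)X\cdot\nabla u\Big]dv_g .
\]

\begin{theo}\label{th2}
In the situation of Theorem \ref{th1}, assume that $u\in L^\infty(M)$. Then $u\in H^1(M)$ and the bubbles can be chosen so that $\max_i\mu_{i,\alpha}\to0$. Along a subsequence,
\[
\kappa\sum_{i=1}^{N_\alpha}\mu_{i,\alpha}^{\pui}\,\delta_{x_{i,\alpha}}\rightharpoonup\nu
\]
for some measure $\nu$, and there is a varifold $\V$ such that
\begin{align}
\Delta_gu+hu&=|u|^{\crit-2}u+\nu,\label{sys1}\\
\|\V\|&=(\Theta-u)\,\nu,\label{sys2}\\
\tfrac{n-2}{2}\,\delta\V(X)&=\mathcal S_u(X)-\int_MX\cdot\nabla\Theta\,d\nu\quad\text{for every smooth }X.\label{sys3}
\end{align}
Moreover,
\begin{equation}\label{energy}
\int_M|\ua|^{\crit}dv_g-N_\alpha\mathcal E\longrightarrow\int_M|u|^{\crit}dv_g+\crit\int_M\Theta\,d\nu .
\end{equation}
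\end{theo}

In \eqref{sys2} the values of $u$ are those of its lower semicontinuous representative, which is the sum of a $C^1$ function and of the Green potential of $\nu$.

The system has a simple geometric meaning. Let
\[
w=\Theta-u .
\]
By \eqref{sys2}, $w\ge0$ $\nu$-almost everywhere. If $u$ is smooth, then $\mathcal S_u(X)=\int X\cdot\nabla u\,d\nu$ by \eqref{sys1}, and \eqref{sys3} becomes
\begin{equation}\label{stat}
\tfrac{n-2}{2}\,\delta\V(X)+\int_MX\cdot\nabla w\,d\nu=0 .
\end{equation}
On $\{w>0\}$, \eqref{sys2} and \eqref{stat} say that \emph{$\V$ is a stationary one-dimensional varifold for the metric $w^{\frac4{n-2}}g$}. Thus the bubbles behave like a gas of geodesics of a metric built from $u$, and this gas is in turn a source term for $u$.

When $\nu=0$ the source term disappears, but the geometric condition remains, as soon as the bubbles are suitably normalized.

\begin{theo}\label{th3}
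In the situation of Theorem \ref{th2}, assume that $\nu=0$ and that $\max_M\ua\to+\infty$. Along a subsequence,
\[
\Big(\sum_i\mu_{i,\alpha}^{\pui}\Big)^{-1}\sum_i\mu_{i,\alpha}^{\pui}\,\delta_{x_{i,\alpha}}\rightharpoonup\bar\nu
\]
for some probability measure $\bar\nu$. There is a varifold $\bar\V$ with $\|\bar\V\|=w\bar\nu$ such that $(\bar\V,\bar\nu)$ satisfies \eqref{stat}. At every atom of $\bar\nu$ we have $w=0$ and $\nabla w=0$.
\end{theo}

\subsection{Consequences on the blow-up picture of \eqref{eq}}

Suppose, in Theorem \ref{th3}, that $w$ is smooth and positive and that $\bar\nu$ is carried by an embedded closed curve. By the constancy theorem \cite{Allard}, this curve is a geodesic of $w^{4/(n-2)}g$ and $w\bar\nu$ is a multiple of its arc length. The great circles in \cite{DMPP1,DMPP2} are therefore forced by the equation, and not only by the symmetries.

For finitely many bubbles we obtain a stability result.

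\begin{corol}\label{cor}
Assume \eqref{eq}, \eqref{below} and one of {\rm(H1)--(H3)}. Suppose that $\ua\rightharpoonup u$ in $H^1(M)$ and that $0$ is a regular value of $\Theta-u$. Then $\ua\to u$ in $C^2(M)$.
\end{corol}

Finally we show that the defect measure $\nu$ does occur. On a flat torus with $h$ constant, a constant $c$ solves \eqref{sys1}--\eqref{sys3} with some $\V\neq0$ if and only if
\begin{equation}\label{condc}
c<\Theta\quad\text{and}\quad hc>|c|^{\crit-2}c .
\end{equation}
All these constants are limits of solutions.

\begin{theo}\label{th4}
Let $M=\R^n/\Zz^n$ with its flat metric, $n\ge3$. Let $h$ be a constant, with $h=0$ if $n\ge7$, and let $c$ satisfy \eqref{condc}. There exist solutions $\ua$ of \eqref{eq}, with $h_\alpha\equiv h$, such that $\ua\to c$ in $L^1(M)$ and $\min_M\ua\to c$.
\end{theo}

For the Yamabe equation on a flat torus, every negative constant is thus a limit of solutions, in every dimension. When $n=6$ and $h>0$, every $c\in(0,h/2)$ is a limit of \emph{positive} solutions. None of these constants solves the equation.

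\medskip\noindent
Let us compare these results with earlier work. For positive solutions, the blow-up analysis initiated by Schoen \cite{Schoen} was carried out without energy bounds by Li--Zhu \cite{LiZhu} and Druet \cite{Druet2} in low dimensions; see also Li--Nguyen \cite{LiNguyen} for a local statement in the flat case. There the blow-up points stay at a fixed distance from each other, so their number is bounded. The role of $h-\frac15S_g-2u$ in dimension $6$ was discovered by Druet \cite{Druet1}. Condition \eqref{below} was studied by Premoselli--V\'etois \cite{PV1}. They proved compactness when $n\ge7$ and $h<c_nS_g$, and showed by examples on the sphere that these assumptions are optimal. Our theorems describe what replaces compactness in low dimensions and for the Yamabe potential. Other constructions with many bubbles, all of which use symmetry or periodicity, can be found in Chen--Wei--Yan \cite{CWY}, Li--Wei--Xu \cite{LWX}, Guo--Li--Pistoia--Yan \cite{GLPY} and Li--Sun \cite{LiSun}. To our knowledge, no necessary condition was known for an unbounded number of bubbles.

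Several ideas are borrowed. The selection of the bubbles follows Schoen \cite{Schoen} and Druet--Hebey \cite{DH}, and the linear estimate of Lemma \ref{one} follows Chen--Lin \cite{ChenLin}. Passing to the limit in Pohozaev identities to locate an unbounded number of singularities is the strategy of Sandier--Serfaty \cite{SS} for Ginzburg--Landau vortices. Varifolds were obtained from such identities by Hutchinson--Tonegawa \cite{HT} for the Allen--Cahn equation. The measure $\nu$ is a relative of the ``strange term'' of Cioranescu--Murat \cite{CM}.

Two questions are left open. We prove the converse of Theorem \ref{th2} only for constants. We also say nothing about sequences that are unbounded on both sides, where the sign-changing bubbles of \cite{PR} can appear.

\medskip\noindent
Section \ref{sec2} collects what we need on Green's functions and bubbles. Theorem \ref{th1} is proved in Section \ref{sec3}. Theorems \ref{th2} and \ref{th3} and Corollary \ref{cor} are proved in Section \ref{sec4}, and Theorem \ref{th4} in Section \ref{sec5}.

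\section{Riemannian preliminaries}\label{sec2}

\subsection{The Green's function and the Pohozaev identity}

Fix $A\ge1+\sup_\alpha\|h_\alpha\|_\infty$. Let $P=\Delta_g+A$ and let $G$ be its Green's function. We write $Gf$ for the potential of a function or a measure $f$. Let $\Gamma(y)=\gamma_n|y|^{2-n}$ be the Euclidean fundamental solution. It is classical \cite{Aubin} that $G$ is symmetric and comparable to $d_g^{2-n}$, and that
\[
|G-\gamma_nd_g^{2-n}|+|\nabla_x(G-\gamma_nd_g^{2-n})|\,=\,o(d_g^{2-n})\quad\text{as }d_g=d_g(x,y)\to0 .
\]
Let $\widehat M$ be the compact space obtained from $M\times M$ by replacing the diagonal with $SM$, so that $(x,\exp_x(te))\to(x,e)$ as $t\to0^+$. For a smooth vector field $X$ we set
\[
K_X(x,y)=\frac{X(x)\cdot\nabla_xG(x,y)+X(y)\cdot\nabla_yG(x,y)}{G(x,y)} .
\]
By the first variation formula for the distance, $K_X$ extends continuously to $\widehat M$, and
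\begin{equation}\label{KX}
K_X(x,e)=-(n-2)\langle\nabla_eX,e\rangle\quad\text{on }SM .
\end{equation}
For $f\in H^1(M)$ we let
\[
Q_X(f)=\int_M\Big[\langle\nabla_{\nabla f}X,\nabla f\rangle-\tfrac12(\dv X)\big(|\nabla f|^2+Af^2\big)\Big]dv_g .
\]
The Pohozaev identity states that $Q_X(f)=\int_M(X\cdot\nabla f)Pf\,dv_g$ when $f\in H^2(M)$. We need it for potentials of measures.

\begin{lemme}\label{poho}
Let $\nu\ge0$ be a measure with $\iint G\,d\nu\,d\nu<\infty$, let $v\in W^{2,q}(M)$ with $q>n$, and let $u=v+G\nu$. Then $u\in H^1(M)$ and
\[
Q_X(u)=\int_M(X\cdot\nabla u)Pv\,dv_g+\int_MX\cdot\nabla v\,d\nu+\frac12\iint K_XG\,d\nu\,d\nu .
\]
\end{lemme}

\begin{proof}
For smooth $\nu$ this is the Pohozaev identity, after symmetrizing the last term. In general, apply it to $\nu_t=e^{-t\Delta_g}\nu\geq0$. As $t\to0$ we have $\nu_t\rightharpoonup\nu$ and $G\nu_t\to G\nu$ in $H^1(M)$. The measures $G\,\nu_t\otimes\nu_t$ converge to $G\,\nu\otimes\nu$ away from the diagonal. Their total masses converge too, so no mass concentrates on the diagonal. Since $K_X$ is bounded, we can pass to the limit in every term.
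\end{proof}

\subsection{Bubbles}

We use two classical facts. By \cite{CGS}, the nonzero nonnegative solutions of $\Delta V=V^p$ in $\R^n$ are the translates and rescalings of $B_0$. Next, the bounded solutions of $\Delta\psi=pB_0^{p-1}\psi$ in $\R^n$ are spanned by the $\partial_iB_0$ and by
\[
Z=B_0+\tfrac2{n-2}\,y\cdot\nabla B_0 .
\]
Indeed, such a solution differs from $\Gamma*(pB_0^{p-1}\psi)$ by a constant. This constant is zero, because the spherical mean of $\psi$ is a multiple of $Z$. Hence $\psi$ has finite energy, and \cite{BE} applies. Note that $Z(0)=1$, that $Z=\Gamma*(pB_0^{p-1}Z)$, and that
\begin{equation}\label{Zint}
\int_{\R^n}B_0^pZ\,dy=0,\qquad \int_{\R^n}B_0^{p-1}Z\,dy=-\frac{n-2}{n+2}\,\kappa\ne0 .
\end{equation}

For $\xi\in M$, let $g_\xi=\lambda_\xi^{4/(n-2)}g$ be a metric with conformal normal coordinates $x$ at $\xi$, as in Lee--Parker \cite{LP}. Thus $\lambda_\xi=1+O(|x|^2)$, $S_{g_\xi}=O(|x|^2)$ and $\det g_\xi=1+O(|x|^{n+1})$, and all derivatives are bounded uniformly in $\xi$. Under (H3) we take $g_\xi$ flat in a ball of fixed radius around $\xi$. With a fixed cutoff function $\eta$, equal to $1$ near $0$ and with small support, we set
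\begin{equation}\label{defU}
U_{\xi,\mu}=\eta(|x|)\,\lambda_\xi\,\mu^{-\pui}B_0(x/\mu).
\end{equation}
When $\xi$ and $\mu$ are understood, we write
\[
U=U_{\xi,\mu},\qquad d=d_g(\xi,\cdot),\qquad \Lambda=\mu^{\pui},\qquad b=\Lambda(\mu+d)^{2-n}.
\]
Then $U+(\mu+d)|\nabla U|\le Cb$ in $M$, and $U\ge b/C$ in a fixed ball around $\xi$. We have $b^{p-1}=\mu^2(\mu+d)^{-4}$, and the standard convolution estimate
\begin{equation}\label{conv}
G\big(b^{p-1}\one_{\{d\ge R\mu\}}\big)\le \frac{C}{1+R+d/\mu}\quad\text{for all }R\ge0 .
\end{equation}
The assumptions (H1)--(H3) are used only through the next lemma.

\begin{lemme}\label{residual}
Let $\xi=\xi_\alpha\in M$, $\mu=\mu_\alpha\to0$ and $r=r_\alpha\to0$. Let $\mathcal R=\Delta_gU+h_\alpha U-U^p$. Then $|\mathcal R|\le Cb$, and:
\begin{enumerate}
\item[(i)] $\mathcal R=p\,\Theta(\xi)U^{p-1}+\mathcal R'$, where $(\mu+d)^2|\mathcal R'|\to0$ uniformly in $B(\xi,r)$ and $G(|\mathcal R'|\one_{B(\xi,r)})\to0$ uniformly in $M$;
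\item[(ii)] if $Y=Y_\alpha$ is bounded in $C^3$, then
\[
\int_M\mathcal R\,Y\cdot\nabla U\,dv_g=-\kappa\Lambda\,(Y\cdot\nabla\Theta)(\xi)-\frac{\delta_{n,6}}{1}\,\kappa\Lambda\,(\Theta\dv Y)(\xi)+o(\Lambda),
\]
where $\delta_{n,6}$ is the Kronecker symbol; the second term vanishes if $\nabla Y(\xi)=0$;
\item[(iii)] $\int_MU^{\crit}dv_g=\mathcal E+o(\Lambda)$.
\end{enumerate}
\end{lemme}

\begin{proof}
By the covariance of the conformal Laplacian,
\[
\mathcal R=\varphi\,U+O(\Lambda),\qquad \varphi=h_\alpha-c_nS_g+c_n\lambda_\xi^{p-1}S_{g_\xi}.
\]
This gives $|\mathcal R|\le Cb$. Since $\int|\nabla U|\,dv_g=O(\Lambda)$, the integral in (ii) equals
\[
-\frac12\int_M\dv(\varphi Y)\,U^2dv_g+O(\Lambda^2).
\]

If $n\le5$, then $(\mu+d)^2b$ and $G(b\one_{B(\xi,r)})$ tend to $0$ uniformly in $B(\xi,r)$ and in $M$ respectively, and $\int U^2dv_g=o(\Lambda)$. This gives (i) and (ii).

If $n=6$, then $U=U^{p-1}$ and $\int U^2dv_g=(\kappa+o(1))\Lambda$, with $U^2/\Lambda$ concentrating at $\xi$. In $B(\xi,r)$, for any $r\to0$, we have $\varphi=2\Theta(\xi)+o(1)$ and $\nabla\varphi=2\nabla\Theta(\xi)+o(1)$. This gives (ii), and (i) follows from \eqref{conv}.

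Under (H2) we have $\varphi=O(d^2)$. Both quantities in (i) are then $O(\mu^{(10-n)/2})+o(1)$. Moreover $\dv(\varphi Y)$ is a linear function of $x$ up to $O(d^2)$, and $U^2dv_g$ is radial up to a factor $1+O(d^2)$. The integral in (ii) is therefore $O(\int d^2U^2dv_g)+O(\Lambda^2)=O(\mu^4)$, which is $o(\Lambda)$ since $n\le9$.

Under (H3), $\varphi=0$ on the support of $U$. Finally, (iii) holds in all cases because $\lambda_\xi^{\crit}dv_g=dv_{g_\xi}=(1+O(|x|^{n+1}))\,dx$.
\end{proof}

\section{A priori pointwise estimates for sums of bubbles}\label{sec3}

In Sections \ref{sec3} and \ref{sec4.1} we write $u$ and $h$ for $\ua$ and $h_\alpha$, except in the definition of $\Theta$, and we pass to subsequences without mention. By \eqref{eq} and \eqref{below} there is a constant $C_1$ such that
\begin{equation}\label{Pu}
Pu=|u|^{p-1}u+(A-h)u\ge u_+^p-AC_1 .
\end{equation}

\subsection{The field seen by one bubble}

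Let $\xi=\xi_\alpha$ be critical points of $u$ with $u(\xi)\to+\infty$, and let $\mu=u(\xi)^{-2/(n-2)}$. Let $r=r_\alpha$ satisfy $r/\mu\to\infty$ and $r\le\sqrt\mu$. We say that $(\xi,r)$ is \emph{admissible} if
\begin{equation}\label{adm}
\Lambda\,u(\exp_\xi(\mu\,\cdot))\to B_0\ \text{ in }C^1_{loc}(\R^n)\quad\text{and}\quad |u|\le Cb\ \text{ in }B(\xi,2r).
\end{equation}
We then set $B=B(\xi,r)$ and
\[
\varrho=\Lambda r^{2-n}\ge1,\qquad \nu_\xi=(Pu)\one_B,\qquad W=G\nu_\xi,\qquad E=u-W .
\]
Thus $W$ is the potential of the bubble, and $E$ is the field created by everything else. We have $PE=0$ in $B$. Since $G1=1/A$, \eqref{Pu} gives
\begin{equation}\label{Epos}
P(E+C_1)\ge0\quad\text{and}\quad E+C_1\ge G\big(u_+^p\one_{M\setminus B}\big)\ge0\quad\text{in }M.
\end{equation}

\begin{lemme}\label{one}
Let $(\xi,r)$ be admissible and let $\psi=u-U$. Then:
\begin{enumerate}
\item[(i)] $|\psi|\le C\varrho$ in $B(\xi,2r)$, and $\psi(\exp_\xi(\mu y))=\Theta(\xi)(1-Z(y))+o(\varrho)$ locally uniformly in $y\in\R^n$;
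\item[(ii)] $E(\xi)=\Theta(\xi)+o(\varrho)$;
\item[(iii)] $|W-U|\le C\varrho$ and $W=(1+o(1))U$ uniformly in $B$;
\item[(iv)] $\nu_\xi(M)=(\kappa+o(1))\Lambda$, and $|W|+(\mu+d)|\nabla W|\le Cb$ in $M$.
\end{enumerate}
\end{lemme}

\begin{proof}
Both $\psi$ and $\nabla\psi$ vanish at $\xi$. In $B(\xi,2r)$,
\begin{equation}\label{eqpsi}
P\psi=a\psi-p\,\Theta(\xi)U^{p-1}+(A-h)\psi-\mathcal R',
\end{equation}
where $|a|\le Cb^{p-1}$ and $\mu^2a(\exp_\xi(\mu\,\cdot))\to pB_0^{p-1}$ locally uniformly. Let
\[
m=\varrho+\sup_{B(\xi,2r)}|\psi|,\qquad \Theta_0=\lim\Theta(\xi)/m .
\]
By Lemma \ref{residual}(i) and elliptic theory, $m^{-1}\psi(\exp_\xi(\mu\,\cdot))$ converges in $C^1_{loc}(\R^n)$ to a bounded function $\psi_0$. It satisfies $\Delta\psi_0=pB_0^{p-1}(\psi_0-\Theta_0)$ and vanishes at $0$ with its gradient. Hence $\psi_0=\Theta_0(1-Z)$.

Restricted to $B(\xi,2r)$, the last two terms of \eqref{eqpsi} have potentials of size $o(m)$. Also $|\psi|\le C\varrho$ on $\partial B(\xi,2r)$. By the maximum principle,
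\[
|\psi|\le C\varrho+C\,G\big(b^{p-1}|\psi|\one_{B(\xi,2r)}\big)+o(m)\quad\text{in }B(\xi,2r).
\]
If $m/\varrho\to\infty$, then $\Theta_0=0$ and $\psi_0=0$. By \eqref{conv} the right-hand side is then $o(m)$, which is absurd. So $m=O(\varrho)$, and (i) follows.

Next we write
\begin{equation}\label{WU}
W-U=G\big((P\psi)\one_B\big)-G\big((PU)\one_{M\setminus B}\big).
\end{equation}
Since $|PU|\le C(b^p+b)$, the last term is $o(\varrho)$ uniformly in $B$. By \eqref{eqpsi}, \eqref{conv} and dominated convergence,
\[
m^{-1}G\big((P\psi)\one_B\big)(\xi)\to-\Theta_0\,\Gamma*(pB_0^{p-1}Z)(0)=-\Theta_0 .
\]
As $E(\xi)=(U-W)(\xi)$, this proves (ii). In the same way, \eqref{WU} gives
\[
|W-U|\le C\varrho\,\frac{\mu}{\mu+d}+o(\varrho)\quad\text{in }B.
\]
This implies (iii), because $U\ge C^{-1}\varrho\,r/(\mu+d)$ in $B$. Finally $|\nu_\xi|\le C(b^p+b)\one_B$. Hence (iv) follows from \eqref{adm}, dominated convergence, the bounds on $G$ and interior gradient estimates.
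\end{proof}

\subsection{Selection and separation of the bubbles}

\begin{prop}\label{landscape}
There exist $\tau\in(0,\frac12)$ and $\mu_0>0$ with the following property. For every $\mu_*\in(0,\mu_0]$ there are a constant $C$ and, for each $\alpha$, critical points $x_i$ of $\ua$, $1\le i\le N_\alpha$, with $\mu_i:=\ua(x_i)^{-2/(n-2)}\le\mu_*$, such that:
\begin{enumerate}
\item[(a)] the balls $B_i=B(x_i,2\tau\sqrt{\mu_i})$ are pairwise disjoint;
\item[(b)] $(x_i,2\tau\sqrt{\mu_i})$ is admissible along any sequence for which $\mu_i\to0$;
\item[(c)] in $B_i$ we have $\ua>0$ and $|\ua-U_i|+|E_i|\le C$; also $W_i\le Cb_i$ in $M$, and $C^{-1}\Lambda_i\le\nu_i(M)\le C\Lambda_i$;
\item[(d)] $|\ua|\le C$ in $M\setminus\bigcup_iB_i$.
\end{enumerate}
Here $U_i$, $b_i$, $\Lambda_i$, $\nu_i$, $W_i$ and $E_i$ are the objects attached above to $(x_i,2\tau\sqrt{\mu_i})$.
\end{prop}

\begin{proof}
Constants denoted by $c$, $C_2$, $C_3$ do not depend on $\tau$, which is fixed in Steps 2 and 3. We often use the following remark. Let $\tilde u=u+C_0+1\ge1$. If $u\le Cs^{-\pui}$ in a ball of radius $s\le1$, then $|\Delta_g\tilde u|\le Cs^{-2}\tilde u$ there. So $\tilde u$ satisfies the Harnack inequality in smaller concentric balls.

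\medskip

\textbf{Step 1: selection.} For $x$ with $u(x)\ge1$ let $\mu(x)=u(x)^{-2/(n-2)}$. We build a set $\mathcal X=\mathcal X_\alpha$ inductively. At each stage we consider the critical points $x$ with $u(x)\ge1$ that lie at distance at least $\mu(x)$ from the points already chosen, and we add one at which $u$ is largest. The process stops after finitely many stages, and:
\begin{itemize}
\item distinct points $\xi,\xi'\in\mathcal X$ satisfy $d_g(\xi,\xi')\ge\max(\mu(\xi),\mu(\xi'))$;
\item every critical point $x$ with $u(x)\ge1$ lies within $\mu(x)$ of some $\xi\in\mathcal X$ with $u(\xi)\ge u(x)$.
\end{itemize}
Let $D=\min(1,d_g(\cdot,\mathcal X))$. We claim that
\begin{equation}\label{weak}
u\le CD^{-\pui}\ \text{ in }M,\qquad u\le Cu(\xi)\ \text{ in }B\big(\xi,\tfrac12\mu(\xi)\big)\ \text{ for }\xi\in\mathcal X .
\end{equation}
If the first bound fails, we rescale $u$ at a maximum point of $D^{\pui}u$. By \eqref{below} and \cite{CGS}, the rescaled functions converge to a translate of a rescaling of $B_0$. So $u$ has local maxima $x$ with $\mu(x)=o(D(x))$, which contradicts the construction. For the second bound, the first one controls $u$ on $\partial B(\xi,\frac12\mu(\xi))$. A much larger interior maximum would lie within $\frac14\mu(\xi)$ of a point of $\mathcal X\setminus\{\xi\}$, and this is impossible. The claim is proved. By the Harnack inequality, if $\mu(\xi)$ is small,
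\begin{equation}\label{core}
u\ge c\,u(\xi)\quad\text{in }B\big(\xi,\tfrac14\mu(\xi)\big).
\end{equation}
For $\xi\in\mathcal X$ we let $d_\xi=\min(1,d_g(\xi,\mathcal X\setminus\{\xi\}))$.

\medskip

\textbf{Step 2: isolated points.} \emph{Let $\tau$ be small. Let $\xi\in\mathcal X$ satisfy $\mu=\mu(\xi)\to0$ and $d_\xi/\mu\to\infty$, and let $s_*=\min(d_\xi/10,\tau\sqrt\mu)$. Then $(\xi,2s_*)$ is admissible.}

By \eqref{weak}, the functions $\Lambda u(\exp_\xi(\mu\,\cdot))$ are locally bounded. Their limit is a nonnegative entire solution, and $0$ is a critical point where it equals $1$. So the limit is $B_0$. Let $s\le s_*$ be the largest radius such that $u\le2U$ in $B(\xi,s)$. Then $s/\mu\to\infty$. In $B(\xi,5s)$ we have $D=d$. By \eqref{weak} and the Harnack inequality on an annulus, $|u|\le Cb$ in $B(\xi,4s)$. Hence $(\xi,2s)$ is admissible.

The function $E+C_1$ is nonnegative and solves $P(E+C_1)=AC_1$ in $B(\xi,2s)$. By Lemma \ref{one}(ii) and the Harnack inequality, $E\le C_2+o(\varrho)$ in $\bar B(\xi,s)$. By Lemma \ref{one}(iii),
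\[
u=W+E\le(1+o(1))U+C_2\quad\text{in }\bar B(\xi,s).
\]
Now $U\ge c\tau^{2-n}$ in $B(\xi,2\tau\sqrt\mu)$. We take $\tau$ so small that $c\tau^{2-n}>4(C_1+C_2)$. Then $u<2U$ in $\bar B(\xi,s)$, and therefore $s=s_*$.

\medskip

\textbf{Step 3: separation.} We say that $\xi\in\mathcal X$ is \emph{crowded} if $d_\xi<10\tau\sqrt{\mu(\xi)}$. \emph{If $\tau$ is small, there is $d_0>0$ such that $d_\xi\ge d_0$ for all $\alpha$ and all crowded points $\xi$.}

Assume the contrary. Among the crowded points, consider those for which $d_\xi$ is minimal, and pick one, $\xi$, for which $\mu=\mu(\xi)$ is largest. Then $\mu\le d_\xi\to0$ and
\begin{equation}\label{crowd}
\Lambda d_\xi^{2-n}\ge(10\tau)^{2-n}.
\end{equation}
Let $\xi'\in\mathcal X\setminus\{\xi\}$, with $\mu'=\mu(\xi')$, be such that
\begin{equation}\label{neigh}
d_g(\xi,\xi')=O(d_\xi),\qquad \mu'=O(\mu),\qquad \mu'=o(d_\xi).
\end{equation}
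Either $\xi'$ is crowded, and then $d_{\xi'}\ge d_\xi$, or $d_{\xi'}\ge10\tau\sqrt{\mu'}$. In both cases Step 2 applies to $\xi'$. It gives an admissible radius $r'$ with
\[
\min\big(d_\xi/5,\,2\tau\sqrt{\mu'}\big)\le r'\le d_g(\xi,\xi')/5 .
\]
The corresponding $\varrho'$ is $O(\Lambda d_\xi^{2-n})$, by \eqref{crowd} and \eqref{neigh}. The ball $B(\xi,\mu/4)$ does not meet $B(\xi',r')$. Hence \eqref{Epos} and \eqref{core} give $E'(\xi')\ge c\Lambda\,d_g(\xi,\xi')^{2-n}-C_1$. Comparing with Lemma \ref{one}(ii) at $\xi'$, we obtain
\begin{equation}\label{compare}
\Lambda\,d_g(\xi,\xi')^{2-n}\le C_3+o(\Lambda d_\xi^{2-n}).
\end{equation}

Suppose first that $d_\xi/\mu\to\infty$, and let $\xi'$ be a nearest neighbour of $\xi$. Then $\mu'\le\mu$: otherwise $\xi'$ would be crowded with $d_{\xi'}\le d_\xi$, against the choice of $\xi$. So \eqref{neigh} holds, and \eqref{compare} gives $\Lambda d_\xi^{2-n}\le2C_3$. This contradicts \eqref{crowd} if we choose $\tau$ with $(10\tau)^{2-n}>2C_3$.

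Suppose now that $d_\xi=O(\mu)$. Then $\Lambda d_\xi^{2-n}\to\infty$, so by \eqref{compare} no $\xi'$ satisfies \eqref{neigh}. Every $\xi'\in\mathcal X$ at distance $O(\mu)$ from $\xi$ has $\mu'=O(\mu)$, by Step 1, and so $\mu'$ is comparable to $\mu$. By \eqref{weak}, the functions $\Lambda u(\exp_\xi(\mu\,\cdot))$ are locally bounded. Their limit is a nonzero nonnegative entire solution with two distinct critical points, coming from $\xi$ and from its nearest neighbour. This contradicts \cite{CGS}.

\medskip

\textbf{Step 4: proof of (a), (b) and (c).} By Step 3, if $\mu_0$ is small, no point with $\mu(\xi)\le\mu_0$ is crowded. We let the $x_i$ be the points of $\mathcal X$ with $\mu(x_i)\le\mu_*$. The radius of $B_i$ is at most $d_{x_i}/5$, which gives (a). Step 2 gives (b).

Along any sequence with $\mu_i\to0$ we have $\varrho=(2\tau)^{2-n}$, so Lemma \ref{one} gives the bounds in (c). It also gives $u=W_i+E_i\ge\frac12U_i-C_1>0$ in $B_i$, by our choice of $\tau$. Arguing by contradiction, these bounds hold uniformly for $\mu_i\le\mu_0$ once $\mu_0$ is small enough. Note that $\nu_i\ge0$, by \eqref{Pu}.

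\medskip

\textbf{Step 5: proof of (d).} Let $x\notin\bigcup_iB_i$. If $D(x)=1$, or if the point of $\mathcal X$ nearest to $x$ has $\mu>\mu_*$, then \eqref{weak} bounds $u(x)$. Otherwise the nearest point is some $x_i$, at a distance $\rho\ge2\tau\sqrt{\mu_i}$. In $B(x,\rho/2)$ we have $D\ge\rho/2$ and $W_i\le Cb_i\le C$. By \eqref{weak} and the Harnack inequality,
\[
u(x)\le C+C\inf_{B(x,\rho/4)}(E_i+C_1).
\]
By \eqref{Epos}, $E_i+C_1$ is a nonnegative supersolution in $M$. Comparing it with a multiple of $G(x,\cdot)$ outside $B(x,\rho/4)$, we see that the infimum is at most $C(E_i(x_i)+C_1)$. This is bounded by (c).
\end{proof}

\subsection{Proof of Theorem \ref{th1}}

Let $\nu_\alpha=\sum_i\nu_i$ and $v_\alpha=\ua-G\nu_\alpha$. Then
\begin{equation}\label{valpha}
Pv_\alpha=\big(|\ua|^{p-1}\ua+(A-h_\alpha)\ua\big)\one_{M\setminus\bigcup_iB_i}
\end{equation}
is bounded, by (d). So $(v_\alpha)$ is bounded in $W^{2,q}(M)$ for every $q<\infty$. Outside the balls, $\sum_iW_i=\ua-v_\alpha\le C$. In $B_j$, $\sum_{i\ne j}W_i=E_j-v_\alpha\le C$.

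By \eqref{core} and the positivity of $\nu_i$, we have $W_i\ge cb_i$ in $M$. Hence $\sum_iU_i\le C$ outside the balls, and $\sum_{i\ne j}U_i\le C$ in $B_j$. With (c) and (d), this proves the first estimate of Theorem \ref{th1}. Since $b_i\ge c\Lambda_i$, evaluating $\sum_iW_i$ at a point outside the balls gives $\sum_i\Lambda_i\le C$. The separation estimate is (a). Finally, the measures $\nu_\alpha$ have bounded mass, so $(G\nu_\alpha)$ is precompact in $W^{1,q}(M)$ for $q<\frac n{n-1}$. \qed

\section{Proof of Theorems \ref{th2} and \ref{th3}}\label{sec4}

\subsection{The balance laws of a bubble}\label{sec4.1}

The force exerted on a bubble by a neighbour can be of order $\Lambda/\sqrt\mu$. The next lemma shows that the total force is nevertheless determined up to $o(\Lambda)$. This is the precision needed to sum over all bubbles.

\begin{lemme}\label{balance}
Let $(\xi,r)$ be admissible, with $r=2\tau\sqrt\mu$ and $\nu_\xi\ge0$, and let $X$ be a fixed smooth vector field. Then
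\begin{gather}
\int_M|E-\Theta|\,d\nu_\xi=o(\Lambda),\qquad \int_MX\cdot\nabla(E-\Theta)\,d\nu_\xi=o(\Lambda),\label{bal}\\
\int_B|u|^{\crit}dv_g=\mathcal E+\crit\kappa\,\Theta(\xi)\Lambda+o(\Lambda).\label{balen}
\end{gather}
\end{lemme}

\begin{proof}
Here $\varrho$ is a constant and $r^{n-2}=O(\Lambda)$. Direct computations give
\begin{equation}\label{ints}
\begin{gathered}
\int_Bd\,(b^p+b)\,dv_g=O(\mu\Lambda),\qquad \int_B\Big(b^{p-1}+\frac b{\mu+d}\Big)dv_g=o(\Lambda),\\
\int_{M\setminus B}\Big(b^{\crit}+\frac{b^2}d\Big)dv_g=o(\Lambda).
\end{gathered}
\end{equation}
By Lemma \ref{one}, \eqref{eqpsi} and Lemma \ref{residual}(i), we have $|\psi|+(\mu+d)^2|P\psi|\le C$ in $B(\xi,2r)$. Hence $|\nabla\psi|\le C/(\mu+d)$ in $B$. Also $|E|\le C$ and $PE=0$ in $B$, so $|\nabla E|\le C/r$ in $B(\xi,r/2)$. The same bound holds in the rest of $B$, since it holds there for $\nabla u$ and $\nabla W$. Therefore
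\begin{equation}\label{grads}
|\nabla E|\le\frac Cr,\qquad |W-U|+(\mu+d)|\nabla(W-U)|\le C\quad\text{in }B.
\end{equation}
By \eqref{ints}, $\int|E-E(\xi)|\,d\nu_\xi=O(\mu\Lambda/r)=o(\Lambda)$. With Lemma \ref{one}(ii), this proves the first part of \eqref{bal}.

For the second part, choose $Y$ bounded in $C^3$ with $Y(\xi)=X(\xi)$ and $\nabla Y(\xi)=0$. Then $|X-Y|+|\nabla Y|\le Cd$. By \eqref{ints} and \eqref{grads}, replacing $X$ by $Y$ produces an error $o(\Lambda)$. Since $E=u-W$ and $PW=\nu_\xi$,
\[
\int_MY\cdot\nabla E\,d\nu_\xi=\int_B(Y\cdot\nabla u)Pu\,dv_g-Q_Y(W).
\]
We compare both terms with their analogues for $U$. Let
\[
\Phi(f)=-\frac1{\crit}(\dv Y)|f|^{\crit}-\frac12\dv\big((A-h)Y\big)f^2 .
\]
We use \eqref{Pu} and integrate by parts. Since $u$ is bounded on $\partial B$,
\[
\int_B(Y\cdot\nabla u)Pu\,dv_g=\int_B\Phi(u)\,dv_g+O(r^{n-1}).
\]
We have $|\Phi(u)-\Phi(U)|\le C(d\,b^p+b)$ in $B$, and $|\Phi(U)|\le C(b^{\crit}+b^2)$ outside. By \eqref{ints}, the right-hand side above equals $\int_M\Phi(U)\,dv_g+o(\Lambda)$. Next, by \eqref{grads}, Lemma \ref{one}(iv) and the bound $|\nabla Y|\le Cd$,
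\[
|Q_Y(W)-Q_Y(U)|\le C\int_B\frac b{\mu+d}\,dv_g+C\int_{M\setminus B}\frac{b^2}d\,dv_g=o(\Lambda).
\]
Finally, by the Pohozaev identity,
\[
\int_M\Phi(U)\,dv_g-Q_Y(U)=-\int_M\mathcal R\,Y\cdot\nabla U\,dv_g .
\]
By Lemma \ref{residual}(ii), this equals $\kappa\Lambda(X\cdot\nabla\Theta)(\xi)+o(\Lambda)$. By Lemma \ref{one}(iv), so does $\int X\cdot\nabla\Theta\,d\nu_\xi$. This proves \eqref{bal}.

In $B$ we have $|u|^{\crit}=U^{\crit}+\crit U^p\psi+O(b^{p-1})$. By Lemma \ref{one}(i), \eqref{Zint} and dominated convergence, $\int_BU^p\psi\,dv_g=\kappa\Theta(\xi)\Lambda+o(\Lambda)$. Thus \eqref{balen} follows from \eqref{ints} and Lemma \ref{residual}(iii).
\end{proof}

\subsection{Proof of Theorem \ref{th2}}

From now on $u$ and $h$ denote the limits again. Suppose that $\mu_{i,\alpha}$ has a positive limit along some sequence. Then \eqref{core} gives $\|u\|_\infty\ge c\mu_*^{-\pui}$, with $c$ independent of $\mu_*$. Choosing $\mu_*$ small in Proposition \ref{landscape}, we thus have $\max_i\mu_{i,\alpha}\to0$. The estimates of Lemmas \ref{one} and \ref{balance} are then uniform in $i$, as we see by applying them to the worst index for each $\alpha$.

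Let $a_\alpha=\nu_\alpha(M)$, which is bounded. Along a subsequence, $\nu_\alpha\rightharpoonup\nu$ and $v_\alpha\to v$ in $C^1(M)$, so that $u=v+G\nu$. By Lemma \ref{one}(iv), $\nu$ is also the limit of $\kappa\sum_i\Lambda_i\delta_{x_i}$. The total volume of the balls is at most $C\sum_i\mu_i\Lambda_i$, which tends to $0$. Hence \eqref{valpha} gives
\begin{equation}\label{Pv}
Pv=|u|^{p-1}u+(A-h)u,
\end{equation}
and this is \eqref{sys1}. The potential $G\nu=u-v$ is bounded. So $\nu$ has no atoms, $\iint G\,d\nu\,d\nu<\infty$, and $u\in H^1(M)$. Summing \eqref{balen} over $i$, and using dominated convergence outside the balls, we get \eqref{energy}.

We now introduce the interaction measure
\[
\pi_\alpha=\sum_{i\ne j}G(x,y)\,\nu_j(dx)\,\nu_i(dy)\ \ge0,
\]
which we regard as a measure on $\widehat M$. In $B_j$ we have $E_j=v_\alpha+\sum_{i\ne j}W_i$. Summing \eqref{bal} over $j$, we obtain, for $\phi\in C^0(M)$ and for smooth $X$,
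\begin{align}
\int_{\widehat M}\phi(x)\,d\pi_\alpha&=\int_M\phi\,(\Theta-v_\alpha)\,d\nu_\alpha+o(a_\alpha),\label{sum1}\\
\frac12\int_{\widehat M}K_X\,d\pi_\alpha&=\int_MX\cdot\nabla(\Theta-v_\alpha)\,d\nu_\alpha+o(a_\alpha).\label{sum2}
\end{align}
In \eqref{sum2} we used the symmetry of $\pi_\alpha$. Taking $\phi=1$ shows that $\pi_\alpha$ has mass $O(a_\alpha)$. We may therefore assume that $\pi_\alpha$ converges weakly on $\widehat M$. The radii of the balls tend to $0$, so the limit coincides with $G\,\nu\otimes\nu$ away from $SM$. \emph{We let $\V$ be the restriction of the limit to $SM$.}

Passing to the limit in \eqref{sum1} gives
\[
\int_M\phi\,G\nu\,d\nu+\int_M\phi\,d\|\V\|=\int_M\phi\,(\Theta-v)\,d\nu,
\]
which is \eqref{sys2}. Passing to the limit in \eqref{sum2}, with \eqref{KX}, gives
\[
\frac12\iint K_XG\,d\nu\,d\nu+\int_MX\cdot\nabla v\,d\nu-\frac{n-2}2\,\delta\V(X)=\int_MX\cdot\nabla\Theta\,d\nu .
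\]
By Lemma \ref{poho} and \eqref{Pv}, the sum of the first two terms is
\[
Q_X(u)-\int_M(X\cdot\nabla u)Pv\,dv_g=\mathcal S_u(X).
\]
This proves \eqref{sys3}. \qed

\subsection{Proof of Theorem \ref{th3} and of Corollary \ref{cor}}

Since $\max_M\ua\to\infty$ and $\nu=0$, we have $a_\alpha>0$, $a_\alpha\to0$, and $v_\alpha\to u$ in $C^1(M)$. Along a subsequence, $\nu_\alpha/a_\alpha\rightharpoonup\bar\nu$ and $\pi_\alpha/a_\alpha\rightharpoonup\bar\V$. By Lemma \ref{one}(iv), $\bar\nu$ is the measure in the statement. For fixed $s>0$, the set $\{d_g(x,y)\ge s\}$ has $\pi_\alpha$-measure $O(a_\alpha^2)$. Hence $\bar\V$ is carried by $SM$. Dividing \eqref{sum1} and \eqref{sum2} by $a_\alpha$ and passing to the limit, we get $\|\bar\V\|=w\bar\nu$ and \eqref{stat}.

Let $x_0$ be an atom of $\bar\nu$, and let $x$ denote normal coordinates at $x_0$. We test \eqref{stat} with $X=\eta(|x|/s)\,x^i\partial_i$ and let $s\to0$. This gives $\|\bar\V\|(\{x_0\})=0$, that is, $w(x_0)=0$. We then test it with $X=\eta(|x|/s)\,\partial_k$. On the support of $X$ we have $|w|\le Cs$ and $|\nabla X|\le C/s$. Therefore
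\[
|\delta\bar\V(X)|\le C\,\bar\nu\big(B(x_0,Cs)\setminus\{x_0\}\big)\to0 .
\]
It follows that $\partial_kw(x_0)=0$. This proves Theorem \ref{th3}.

Let now $(\ua)$ be as in Corollary \ref{cor}. By \eqref{core}, each bubble carries a fixed amount of $\int|\ua|^{\crit}$, so $(N_\alpha)$ is bounded. Then $u$ is bounded by Theorem \ref{th1}, and $\nu=0$ in Theorem \ref{th2}. If $\max_M\ua\to\infty$ along a subsequence, then $\bar\nu$ is a finite sum of Dirac masses. By Theorem \ref{th3}, $0$ is then a critical value of $w$, which is excluded. So $(\ua)$ is bounded in $L^\infty(M)$, and elliptic theory gives the convergence in $C^2(M)$. \qed

\section{A situation where the limit is not a solution}\label{sec5}

We prove Theorem \ref{th4}. The solutions have their bubbles on a lattice which is much finer in one direction than in the others. Let
\[
f(s)=|s|^{p-1}s-hs,\qquad \sigma(c)=\frac{\Theta-c}{-f(c)} .
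\]
The function $\sigma$ is positive on the set defined by \eqref{condc}. If $\Theta=0$, then $\sigma(c)=(|c|^{p-1}-h)^{-1}$. If $n=6$, then $\sigma$ is a nonconstant rational function on each side of $0$. In both cases $\sigma'$ has finitely many zeros. By a diagonal argument, it is enough to prove the theorem for a constant $c_0$ with $\sigma'(c_0)\ne0$.

\medskip

\textbf{Step 1: the lattice.} Let $\delta=1/\alpha$ and $\ell=\delta/k$, where $k$ is a large integer, and let
\[
T=\R^n/\big(\ell\Zz\times(\delta\Zz)^{n-1}\big).
\]
A solution on $T$ lifts to a solution on $M$. Let $H$ and $H_\delta$ be the Green's functions with zero mean of $\Delta$ on $T$ and on $\R^n/(\delta\Zz)^n$. Then
\[
H(x)=\sum_{j=0}^{k-1}H_\delta(x-j\ell e_1).
\]
By scaling, $H_\delta=\Gamma+O(\delta^{2-n})$ and $\nabla H_\delta=\nabla\Gamma+O(\delta^{1-n})$ in the cube $[-\frac\delta2,\frac\delta2]^n$. Let $m=\lim_{x\to0}(H-\Gamma)(x)$. Then
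\[
m=2\sum_{1\le j\le k/2}\Gamma(j\ell e_1)+O(k\delta^{2-n}).
\]
As $k\to\infty$, uniformly in $\delta$, $m$ is thus equivalent to a positive multiple of $\ell^{2-n}$ if $n\ge4$, and of $\ell^{-1}\ln k$ if $n=3$. Writing $|x|$ for the distance to $0$ in $T$, we also get
\begin{equation}\label{H}
\begin{gathered}
-o(m)\le H\le\Gamma(|x|)+Cm,\qquad \|H\|_{L^1(T)}\le C\delta^2,\\
|H-\Gamma-m|\le C\ell^{1-n}|x|\quad\text{for }|x|\le\ell/2 .
\end{gathered}
\end{equation}
Now $m|T|$ is equivalent to a positive multiple of $\delta^2k^{n-3}$ if $n\ge 4$, and of $\delta^2\ln k$ if $n=3$. We can therefore choose $k=k_\alpha\to\infty$ so that
\begin{equation}\label{choice}
m|T|\to\sigma(c_0).
\end{equation}

\textbf{Step 2: the approximate solution.} Let $(c,\beta)$ range over a small closed rectangle centered at $(c_0,0)$. All the estimates below are uniform in $(c,\beta)$. We define $\mu$ and $\Lambda=\mu^{\pui}$ by
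\[
\kappa\Lambda m=\Theta-c+\beta .
\]
Then $\Lambda$ is comparable to $1/m$ and to $|T|$, and $\mu\le C\ell^2$. In this section we let $B=B(0,\ell/4)$ and
\[
U=\mu^{-\pui}B_0(\cdot/\mu)\,\one_B,\qquad Z_\mu=Z(\cdot/\mu),\qquad W=H*U^p .
\]
By \eqref{H}, $W\ge-o(1)$ in $T$ and $|W|\le C$ outside $B$. Moreover,
\begin{equation}\label{Wexp}
c+W=U+\Theta+\beta+O(|x|/\ell)+o(1)\quad\text{in }B.
\end{equation}
A direct computation gives $\int_T(U^{p-1}+U)\,dx=o(\Lambda)=o(1/m)$. Hence, by \eqref{H}, for every fixed $R\geq0$,
\begin{equation}\label{tight}
\big\||H|*(U^{p-1}\one_{\{|x|\ge R\mu\}})\big\|_\infty\le\frac C{1+R}+o(1).
\end{equation}
In the same way $\||H|*U\|_\infty=o(1)$ if $n\le5$. We also have $\|H*F\|_\infty\le C\delta^2\|F\|_\infty$ for bounded $F$.

We look for a solution $u=c+W+\phi$, where $\phi$ is continuous and even and $\phi(0)=0$. We first solve, for $\phi$ and $\lambda\in\R$, the equation
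\begin{equation}\label{proj}
\phi+\lambda\,H*(U^{p-1}Z_\mu)=H*\big(f(u)-U^p\big).
\end{equation}
If in addition $\lambda=0$ and $\int_Tf(u)\,dx=0$, then $u=c+H*f(u)$ solves \eqref{eq}.

\medskip

\textbf{Step 3: solution of \eqref{proj}.} Let
\[
\mathcal L(\phi,\lambda)=\phi-H*(pU^{p-1}\phi)+\lambda\,H*(U^{p-1}Z_\mu).
\]
This is a Fredholm operator of index $0$ with values in the even continuous functions. We claim that its inverse is uniformly bounded for $\alpha$ large. Otherwise there is a sequence with $\|\phi\|_\infty+|\lambda|=1$ and $\mathcal L(\phi,\lambda)\to0$. By \eqref{H} and \eqref{tight}, $\phi(\mu\,\cdot)$ converges locally uniformly to an even bounded function $\phi_0$ with $\phi_0(0)=0$ and
\[
\phi_0=\Gamma*\big(pB_0^{p-1}\phi_0-\lambda_0B_0^{p-1}Z\big),\qquad \lambda_0=\lim\lambda .
\]
Integrating against $B_0^{p-1}Z$ gives $\lambda_0=0$. Then $\phi_0$ is a bounded solution of the linearized equation, so $\phi_0=0$. By \eqref{tight}, $\|\phi\|_\infty\to0$, a contradiction.

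Fix $K>0$ and let $\|\phi\|_\infty\le K$. Then $u-U$ is bounded. For every $\varepsilon>0$ and for bounded $s$,
\[
\big||U+s|^{p-1}-U^{p-1}\big|\le\varepsilon U^{p-1}+C_\varepsilon .
\]
The term $-hU$ vanishes if $n\ge7$, equals $-p\Theta U^{p-1}$ if $n=6$, and has a potential of size $o(1)$ if $n\le5$. Using \eqref{Wexp} and \eqref{tight}, we can therefore write
\[
f(u)-U^p=pU^{p-1}(\phi+\beta)+F(\phi),
\]
where the map $\phi\mapsto H*F(\phi)$ has size $o(1)$ and Lipschitz constant $o(1)$ in the uniform norm. Equation \eqref{proj} becomes
\[
\mathcal L(\phi,\lambda)=\beta\,H*(pU^{p-1})+H*F(\phi).
\]
For $K$ fixed and large, the contraction principle gives a unique solution with $\|\phi\|_\infty\le K$. It depends continuously on $(c,\beta)$, and $\|\phi\|_\infty\le C|\beta|+o(1)$. Rescaling and integrating against $B_0^{p-1}Z$ as above, we find
\begin{equation}\label{red1}
\lambda=\lambda_*\beta+o(1),\qquad \lambda_*=p\,\frac{\int B_0^{p-1}Z\,dy}{\int B_0^{p-1}Z^2dy}.
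\end{equation}
By \eqref{Zint}, $\lambda_*\neq0$.

\medskip

\textbf{Step 4: the reduced equations.} We have $|f(u)-U^p|\le C(1+U^{p-1}+U)$. So $u-c$ is the convolution of $H$ with a function whose $L^1$ norm is $O(|T|)$. By \eqref{H},
\begin{equation}\label{mean}
\frac1{|T|}\int_T|u-c|\,dx\le C\delta^2 .
\end{equation}
Since $u$ is bounded outside $B$ and $|B|=o(|T|)$, it follows that
\[
\int_Tf(u)\,dx=\kappa\Lambda+|T|f(c)+o(|T|).
\]
By \eqref{choice} and the definitions of $\Lambda$ and $\sigma$,
\begin{equation}\label{red2}
\frac1{|T|}\int_Tf(u)\,dx=\frac{\beta-f(c)\big(\sigma(c)-\sigma(c_0)\big)}{\sigma(c_0)}+o(1).
\end{equation}
The principal parts of \eqref{red1} and \eqref{red2} define a map of $(c,\beta)$ with a nondegenerate zero at $(c_0,0)$. By degree theory, there exist $(c_\alpha,\beta_\alpha)\to(c_0,0)$ at which $\lambda=0$ and $\int_Tf(u)\,dx=0$. The corresponding functions $\ua$ solve \eqref{eq}. They converge to $c_0$ in $L^1(M)$, by \eqref{mean}. Finally $W\ge-o(1)$ and $\|\phi\|_\infty\to0$, so $\min_M\ua\to c_0$. This proves Theorem \ref{th4}. \qed

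\end{document}
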